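# Non-abelian Hodge theory in characteristic $p$ for varieties of any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Zhu proved that, on a curve in characteristic $p$, the stack of flat $G$-bundles is a twist of the stack of $G$-Higgs bundles by a torsor over the Hitchin base. They asked for a generalization to higher dimension. We prove one for every reductive group $G$ and every smooth projective variety, when $p$ exceeds a bound depending only on $G$ and the Hilbert polynomial. No nilpotence is assumed, and the correspondence can be chosen to preserve semistability. We also show that the bound must depend on $G$, even for the reductions of one fixed surface.

## 1. Results

### 1.1. Previous work

For a curve of genus at least two, with $p$ prime to the order of the Weyl group, Chen and Zhu [CZ] construct an isomorphism
$$\mathcal H\times^{\mathcal P}\mathrm{Higgs}_G\simeq \mathrm{Loc}_G$$
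over the Hitchin base. Here $\mathcal H$ is a torsor under a Picard stack $\mathcal P$. For $\mathrm{GL}_n$, the resulting étale-local isomorphism is due to Groechenig [Gr], following [BB]. Later work gives semistable versions [dCGZ, HZ] and logarithmic and parabolic versions [dCZ, Sh]. All of this concerns curves.

In any dimension, differential operators form an Azumaya algebra on the Frobenius-twisted cotangent bundle [BMR]. The difficulty is to split it on spectral covers. The best results I know are these.

* Ogus and Vologodsky [OV] treat varieties that lift modulo $p^2$, under a nilpotence condition. See [SSW] for principal bundles.
* Hao [Ha] obtains a correspondence without nilpotence for $\mathrm{GL}_n$ on abelian varieties.
* Kubrak and Travkin [KT] prove local splitting results for proper maps $\pi$ with $R^1\pi_*\mathcal O=R^2\pi_*\mathcal O=0$.
* Zhang [Zh] shows that splitting can fail. His examples have non-closed global one-forms, so they do not lift modulo $p^2$.

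### 1.2. Notation

Let $k$ be algebraically closed of characteristic $p>0$. Let $X/k$ be smooth, projective and connected of dimension $d$, with relative Frobenius $F:X\to X'$. Let $G$ be a split reductive group over $\mathbb Z$, with Lie algebra $\mathfrak g$ and a fixed closed embedding $G\subset\mathrm{GL}_n$.

Write $\mathrm{Loc}_G$ for the stack of $G$-bundles on $X$ with integrable connection, and $\Psi$ for $p$-curvature. Write $\mathrm{Higgs}_G$ for the stack of $G$-Higgs bundles on $X'$. The components of a Higgs field are required to commute. Characteristic polynomials map both stacks to the affine space
$$B=\bigoplus_{i=1}^n H^0(X',\mathrm{Sym}^i\Omega_{X'}).$$
For $\mathrm{Loc}_G$ this is recalled in §5.

Let $\lambda$ be the tautological section of the pullback of $\Omega_{X'}$ to $T^*X'$. The *spectral scheme* $Z\subset T^*X'\times B$ is the zero scheme of
$$\lambda^n+b_1\lambda^{n-1}+\dots+b_n.$$
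It is finite over $X'\times B$, since each fibre coordinate satisfies a monic equation.

For an $X'$-scheme $Y$, put $Y^\dagger=X\times_{X'}Y$. There is a canonical derivation $d:\mathcal O_{Y^\dagger}\to\mathcal O_{Y^\dagger}\otimes\Omega_X$ killing $\mathcal O_Y$. A *flat line bundle* on $Y^\dagger$ is a line bundle with an integrable connection relative to this derivation.

For $c\in k$ and a $B$-scheme $S$, define the groupoids
$$\mathcal H_c(S)=\{\text{flat line bundles on }Z_S^\dagger\text{ with }\Psi=c\lambda\},\qquad
\mathcal P(S)=\{\text{line bundles on }Z_S\}.$$
Cartier descent [Ka, Theorem 5.1] gives $\mathcal P=\mathcal H_0$. Hence $\mathcal H_c$ is a $\mathcal P$-torsor as soon as it has sections étale locally on $B$.

### 1.3. New results

**Theorem A.** *Fix $G\subset \mathrm{GL}_n$. Let $\mathcal X\to S_0$ be smooth and projective with geometrically connected fibres of dimension $d$, where $S_0$ is of finite type over $\mathbb Z$. There are integers $p_0\ge M\ge1$ such that the following hold for every geometric fibre $X$ of characteristic $p>p_0$.*

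1. *The stack $\mathcal H=\mathcal H_{1/M}$ is a $\mathcal P$-torsor for the étale topology on $B$.*
2. *The stack $\mathcal P$ acts on $\mathrm{Higgs}_G$, and there is an isomorphism over $B$*
$$\mathcal H\times^{\mathcal P}\mathrm{Higgs}_G\xrightarrow{\ \sim\ }\mathrm{Loc}_G.$$
3. *There are an étale surjection $U\to B$ and an isomorphism*
$$\mathrm{Higgs}_G\times_BU\simeq\mathrm{Loc}_G\times_BU$$
*preserving slope semistability and slope stability. If a geometric point $(E',\phi)$ corresponds to $(E,\nabla)$, then $(E,\Psi)$ is Zariski locally isomorphic to $F^*(E',\phi)$, and $E$ is deformation equivalent to $F^*E'$.*

Taking $S_0$ to be the open part of a Hilbert scheme of $\mathbb P^{2d+1}$ that parametrizes smooth connected varieties shows that $p_0$ can be chosen to depend only on $G$ and the Hilbert polynomial of a projective embedding. For a variety over a number field, the theorem holds at all but finitely many primes.

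For $\mathrm{GL}_n$ we have $M=1$. Part (1) then says that the Azumaya algebra splits on $Z$, étale locally on $B$. This includes singular and non-reduced spectral covers. For general $G$, the correspondence preserves all $G$-invariant polynomials of the Higgs field, not only those recorded by $B$.

The main step is a criterion valid in every characteristic.

**Theorem B.** *Let $\mathfrak X$ be a smooth $p$-adic formal lift of $X'$ to $W(k)$. Let $\mathfrak Z\to T^*\mathfrak X$ be an affine morphism of $p$-adic formal schemes topologically of finite type over $W(k)$. Assume that*
$$H^2(\mathfrak Z,\mathcal O)\ \text{ has no $p$-torsion.}$$
*Let $Z\to B$ be any proper morphism with $B$ affine of finite type over $k$, and let $Z\to\mathfrak Z\otimes k$ be a $k$-morphism.*

*Then, for every $c\in k$, there are an étale surjection $U\to B$ and a flat line bundle on $Z_U^\dagger$ with $p$-curvature $c\lambda$. It can be chosen algebraically equivalent to zero on every geometric fibre over $U$.*

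Chen and Zhu pointed to liftability modulo $p^2$ as a necessary condition in higher dimension. Even liftability to $W(k)$ is not sufficient.

**Theorem C.** *Let $\mathcal X$ be a smooth projective model, over a finitely generated ring $R\subset\mathbb C$, of a compact quotient of the complex $2$-ball by a torsion-free lattice. After inverting a nonzero element of $R$, every geometric fibre $X$ of positive characteristic lifts to $W(k)$ and has the following property. For some $n$, there is $b\in B(k)$ over which $\mathrm{Higgs}_{\mathrm{GL}_n}$ is nonempty and $\mathrm{Loc}_{\mathrm{GL}_n}$ is empty.*

Thus $p_0$ in Theorem A cannot be independent of $G$.

**Scope.** I do not compute $p_0$, and for curves I do not improve the range of primes in [CZ]. Section 6 gives cases with explicit primes and recovers the torsor theorem of [CZ] in its full range. For $d>1$ the map $Z\to B$ need not be flat, and $\mathcal P$ is not claimed to be algebraic.

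**Sources of ideas.** Section 2 builds a Witt vector version of the Deligne–Illusie cocycle [DI] and of exponential twisting [LSZ]. Lifting that cocycle to characteristic zero was suggested by the Hodge–Tate gerbe [BL]. The use of additivity in §3 is related to [OV, §4] and to Heuer's $p$-adic Simpson correspondence [He]. The twisting in §5 follows [CZ], and the use of algebraically trivial twists follows [dCGZ, HZ].

## 2. A formal solution

In §§2 and 7 we identify $X'$ with $X$ as a scheme, using the projection $X'\to X$. Then $F$ is the absolute Frobenius, and the Cartier operator $\mathsf C$ is $p^{-1}$-linear.

Write $\iota:\mathcal O_Y\to\mathcal O_{Y^\dagger}$ for the inclusion. For a coordinate vector field $v$ and a function $\beta$, Jacobson's formula gives $(v+\beta)^p=\beta^p+v^{p-1}(\beta)$. Hence $\Psi(d+\theta)$ is additive in the closed form $\theta$. For $f\in\mathcal O_Y$ and a closed form $\omega$ on $X$, we get
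$$\Psi\big(d+\iota(f)\omega\big)=f^p\otimes\omega-f\otimes\mathsf C\omega\ \in\ \mathcal O_Y\otimes\Omega_{X'}.\tag{2.1}$$

Let $\mathsf F,\mathsf V,[\,\cdot\,]$ and $w_m$ denote the Frobenius, Verschiebung, Teichmüller and ghost maps of $p$-typical Witt vectors.

Keep the hypotheses of Theorem B, and put $Z_0=\mathfrak Z\otimes k$. Choose a finite ordered cover of $\mathfrak X$ by affines $\mathfrak U_i$ with étale coordinates. Over an intersection $\mathfrak U_I$, let
$$A_I\to R_I\to Q_I$$
be the coordinate rings of $\mathfrak X$, $T^*\mathfrak X$ and $\mathfrak Z$. A bar denotes reduction of these rings modulo $p$, and $\partial$ is the Čech differential. The complex $Q^\bullet$ computes $H^*(\mathfrak Z,\mathcal O)$.

**Lemma 2.1.** *The group $H^2(W(Q^\bullet))$ has no $p$-torsion.*

*Proof.* Let $y$ be a $2$-cocycle such that $py$ is a coboundary. Suppose $y=\mathsf V^my'$. Then the zeroth component $y'_0$ is a cocycle, and $w_m(py)=p^{m+1}y'_0$ is a coboundary. By hypothesis, $y'_0=\partial u_m$ for some $u_m$.

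The cocycle $y-\partial\mathsf V^m[u_m]$ lies in $\mathsf V^{m+1}W$, and its $p$-fold multiple is still a coboundary. Starting at $m=0$ and iterating gives $y=\partial\sum_m\mathsf V^m[u_m]$. ∎

**Proposition 2.2.** *There is a compatible system of flat line bundles on $Z_0^\dagger\times\operatorname{Spec}k[t]/(t^m)$, for $m\ge1$, with $p$-curvature $t\lambda$ and trivial for $m=1$.*

*Proof.* **Step 1: a cocycle in characteristic zero.** Choose a lift $\Phi_i$ of the absolute Frobenius on each $\mathfrak U_i$. It acts on $A_I$ whenever $i\in I$. Since $A_I$ is $p$-torsion-free, there is a unique ring homomorphism $s_i:A_I\to W(A_I)$ with $w_ms_i=\Phi_i^m$ for all $m$ [Il, 0.1.3].

For $i,j\in I$, define an additive map $\delta_{ij}:A_I\to W(A_I)$ by $\mathsf V\delta_{ij}=s_j-s_i$. Then
$$\delta_{ij}+\delta_{jl}=\delta_{il},\qquad w_m\delta_{ij}=\frac{\Phi_j^{m+1}-\Phi_i^{m+1}}p.\tag{2.2}$$
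The identity $z\,\mathsf Vz'=\mathsf V(\mathsf Fz\cdot z')$ gives
$$\delta_{ij}(ab)=\mathsf Fs_j(a)\,\delta_{ij}(b)+\mathsf Fs_i(b)\,\delta_{ij}(a).\tag{2.3}$$

Since $\mathsf{FV}=p$, the map $\mathsf F$ induces a ring homomorphism
$$R_I=W(R_I)/\mathsf VW(R_I)\longrightarrow W(R_I)/p,\qquad f\longmapsto[f^p].$$
This makes $W(R_I)/p$ an $\bar R_I$-algebra. By (2.3), $\delta_{ij}$ induces a derivation $\bar A_I\to W(R_I)/p$. As $k$ is perfect, we obtain an $\bar R_I$-linear map
$$\bar R_I\otimes_{\bar A_I}\Omega_{\bar A_I/k}\longrightarrow W(R_I)/p.\tag{2.4}$$

For $i<j$, write $\lambda=\sum_a\xi_a\,dx_a$ in the coordinates of $\mathfrak U_i$, and set
$$h_{ij}=\sum_a[\xi_a^p]\,\delta_{ij}(x_a)\in W(R_{ij}).$$
Modulo $p$, this is the image of $\lambda$ under (2.4). So (2.2) shows that $\partial h=py$ for a $2$-cochain $y$. The rings $W(R_I)$ are $p$-torsion-free, so $y$ is a cocycle. By Lemma 2.1, its image in $W(Q^\bullet)$ equals $\partial u$ for some $1$-cochain $u$.

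**Step 2: a cocycle on $Z_0^\dagger$.** Put $\bar R_I^\dagger=\bar A_I\otimes_{F,\bar A_I}\bar R_I$, and define $\bar Q_I^\dagger$ in the same way. The homomorphism
$$\rho:\bar R_I^\dagger\to\bar R_I,\qquad a\otimes f\mapsto af^p,$$
is injective: it identifies $\bar R_I^\dagger$ with $\bar A_I[\xi_1^p,\dots,\xi_d^p]$. The composite $\rho\iota$ is Frobenius, so it induces $\mathsf F$ on $W(\bar R_I)$. Set
$$h_{ij}^\dagger=\sum_a[\iota\xi_a]\,\overline{\delta_{ij}(x_a)}\in W(\bar R_{ij}^\dagger).$$
Then $\rho(\partial h^\dagger)=p\bar y=\rho(\iota\mathsf V\bar y)$. Hence $\partial h^\dagger=\iota\mathsf V\bar y$. After pulling back to $Z_0^\dagger$, the cochain
$$g=h^\dagger-\iota\mathsf V\bar u$$
is therefore a $1$-cocycle with values in the rings $W(\bar Q_{ij}^\dagger)$.

**Step 3: the connection.** For any $\mathbb Z_{(p)}$-algebra $A$, the Artin–Hasse series
$$\mathrm{AH}(z)=\exp\Big(\sum_{m\ge0}w_m(z)\,t^{p^m}/p^m\Big)$$
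has $p$-integral coefficients in the components of $z$. It defines a homomorphism $W(A)\to1+tA[[t]]$. With $dt=0$, we have the universal identity
$$d\log\mathrm{AH}(z)=\sum_m t^{p^m}D_m(z),\qquad D_m(z)=\sum_{l\le m}z_l^{p^{m-l}-1}dz_l,$$
because $dw_m=p^mD_m$.

Let $\zeta_i=p^{-1}\Phi_i^*$, acting on one-forms on $\mathfrak U_i$. These forms are $p$-torsion-free, so (2.2) gives
$$D_m(\delta_{ij}x_a)=\zeta_j^{m+1}(dx_a)-\zeta_i^{m+1}(dx_a).\tag{2.5}$$
Modulo $p$, we have $\zeta_i(f\,dx)=f^p(x^{p-1}dx+\text{an exact form})$. Thus $\zeta_i$ is $p$-linear modulo $p$, takes values in closed forms, and satisfies $\mathsf C\zeta_i=\mathrm{id}$.

Define a closed form on the part of $Z_0^\dagger$ over $\mathfrak U_i$ by
$$\theta_i=\sum_{m\ge0}\sum_a t^{p^m}\iota(\xi_a)^{p^m}\,\zeta_i^{m+1}(dx_a).$$
It does not depend on the coordinates used to write $\lambda$. Indeed, $\iota(f)^{p^m}=f^{p^{m+1}}$ for $f\in\bar A_I$, and $\zeta_i^{m+1}$ is $p^{m+1}$-linear.

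The derivation $d$ kills the image of $\iota$. Therefore $D_m(\iota\mathsf V\bar u)=0$ and $D_m([\iota\xi]z)=\iota(\xi)^{p^m}D_m(z)$. By (2.5),
$$d\log\mathrm{AH}(g_{ij})=\theta_j-\theta_i.$$
So the rules $e_j=\mathrm{AH}(g_{ij})^{-1}e_i$ and $\nabla e_i=-\theta_ie_i$ define a flat line bundle modulo each power of $t$. It is trivial modulo $t$. By (2.1), its $p$-curvature is the telescoping sum
$$-\sum_{m,a}\Big((t\xi_a)^{p^{m+1}}\otimes\zeta_i^{m+1}(dx_a)-(t\xi_a)^{p^m}\otimes\zeta_i^m(dx_a)\Big)=t\lambda.\qquad∎$$

## 3. Proof of Theorem B

Write $B=\operatorname{Spec}\Lambda$. Pull the system of Proposition 2.2 back to $Z^\dagger$.

**Algebraization.** The scheme $Z^\dagger$ is finite over $Z$, hence proper over $B$. By Grothendieck's existence theorem [EGA III, 5.1.4], the system comes from a line bundle $L$ on $Z^\dagger\times_B\operatorname{Spec}\Lambda[[t]]$.

The connection is a *linear* map between coherent sheaves on the corresponding base change of $Z$, so it algebraizes too. The Leibniz rule, integrability and the equation $\Psi=t\lambda$ are equalities of linear maps between such sheaves. They hold after completion, so they hold.

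**Approximation.** The map $\Lambda[t]\to\Lambda[[t]]$ is regular, since $\Lambda[t]$ is excellent. By Popescu's theorem [Po], $\Lambda[[t]]$ is a filtered colimit of smooth $\Lambda[t]$-algebras. Our data are finitely presented, so they descend to one of these algebras. We obtain:

* a smooth morphism $t:Y\to\mathbb A^1_B$;
* a flat line bundle $L$ on $Z_Y^\dagger$ with $p$-curvature $t\lambda$;
* a section $e:B\to Y$, given by $\Lambda[[t]]\to\Lambda$, along which $L$ is trivial.

The union of the connected components of fibres of $Y\to B$ that meet $e$ is open [EGA IV, 15.6.5]. Replace $Y$ by this open set. Then $L$ is algebraically equivalent to zero over every geometric point of $Y$.

**Addition.** The morphism
$$Y\times_BY\to\mathbb A^1_B,\qquad(y_1,y_2)\mapsto t(y_1)+t(y_2),$$
is smooth. It is also surjective. Indeed, over each geometric point of $B$, the image of $t$ is a dense open subset of $\mathbb A^1$, and the sum of two such subsets is $\mathbb A^1$.

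The preimage of the constant section $c$ is therefore smooth and surjective over $B$. Over it, $\mathrm{pr}_1^*L\otimes\mathrm{pr}_2^*L$ has $p$-curvature $c\lambda$ and is fibrewise algebraically equivalent to zero. A smooth surjection has a section after an étale surjective base change. This proves Theorem B. ∎

## 4. A substitute for the regular centralizer

We need line bundles on the spectral scheme to act on $G$-bundles. For a commuting tuple $\phi\in\mathfrak g(A)^d$, let $A[\phi]\subset\mathrm{Mat}_n(A)$ be the algebra it generates. Let $\Sigma(A)\subset\mathrm{GL}_n(A)$ be the union of the groups $A[\phi]^\times$ over all such tuples. Fix a split maximal torus $T_0$ and a Borel subgroup containing it.

**Lemma 4.1.** *There are positive integers $M\mid N$, a $G$-equivariant linear map $r:\mathfrak{gl}_n\to\mathfrak g$ over $\mathbb Z[1/N]$ with $r|_{\mathfrak g}=M\cdot\mathrm{id}$, and maps $\nu:\Sigma(A)\to G(A)$, natural in the $\mathbb Z[1/N]$-algebra $A$, such that:*

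* **(a)** *$\nu$ commutes with conjugation by $G(A)$.*
* **(b)** *On each $A[\phi]^\times$, $\nu$ is a homomorphism whose values commute with $\phi$.*
* **(c)** *$\nu(1+\epsilon x)=1+\epsilon r(x)$ for $x\in A[\phi]$, where $\epsilon^2=0$.*
* **(d)** *If $P$ is a standard parabolic and $\phi\in(\operatorname{Lie}P)(A)^d$, then $\nu(A[\phi]^\times)\subset P(A)$.*

For classical groups there are explicit choices. Here $*$ denotes the adjoint for the bilinear form.

| $G$ | $\nu(g)$ | $r(x)$ | $M=N$ |
|---|---|---|---|
| $\mathrm{GL}_n$ | $g$ | $x$ | $1$ |
| $\mathrm{SL}_n$ | $g^n/\det g$ | $nx-\operatorname{tr}x$ | $n$ |
| $\mathrm{SO}_n,\ \mathrm{Sp}_n$ | $g(g^*)^{-1}$ | $x-x^*$ | $2$ |

*Proof.* Choose a $G$-equivariant projection $r_0:\mathfrak{gl}_n\to\mathfrak g$ over $\mathbb Q$. If $e_\mu$ is the projector onto a $T_0$-weight space of $\mathbb Q^n$, then $r_0(e_\mu)$ lies in $\mathfrak g^{T_0}=X_*(T_0)\otimes\mathbb Q$. Choose $M$ so that $r=Mr_0$ sends every $e_\mu$ into $X_*(T_0)$.

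For $x,x'\in A[\phi]$, equivariance gives successively
$$[\phi_i,r(x)]=r([\phi_i,x])=0,\qquad[r(x),r(x')]=r([r(x),x'])=0.\tag{4.1}$$

We will show that $\exp\circ\, r\circ\log$ is well defined and algebraic. Call a finite-dimensional local $\mathbb C$-algebra a *test algebra*. Every finitely generated $\mathbb Q$-algebra embeds in a finite product of test algebras. To see this, use primary decomposition to embed it in a finite product of Artinian local rings. Then choose coefficient fields and extend each of them to $\mathbb C$.

Introduce variables $u_\alpha$ for $\alpha\in\{0,\dots,n-1\}^d$, and put
$$g(u)=1+\sum_\alpha u_\alpha\phi^\alpha,\qquad\Delta=\det g(u).$$
By Cayley–Hamilton, $A[\phi]^\times$ consists of the values of $g(u)$ at which $\Delta$ is invertible.

**Step 1: test algebras.** Let $(A,\mathfrak m)$ be a test algebra, with a commuting tuple $\phi$. We claim that there is $\nu_A\in G(A[u,\Delta^{-1}])$ such that, for $A$-valued $u$,
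$$\nu_A(u)=\exp r(z)\quad\text{whenever }z\in A[\phi]\text{ and }\exp z=g(u).\tag{4.2}$$

View $G(A)$ as a connected complex algebraic group with maximal torus $T_0(\mathbb C)$. The parts of the Jordan decompositions $\phi_i=s_i+n_i$ lie in $\mathfrak g(A)\cap\mathbb C[\phi]$, and they all commute. After conjugating by $G(A)$, we may assume that $s_i\in\operatorname{Lie}T_0(\mathbb C)$ and that the $n_i$ modulo $\mathfrak m$ lie in the nilradical of the fixed Borel subalgebra.

Let $e_\xi\in\mathbb C[\phi]$ be the projector for a joint eigenvalue $\xi\in\mathbb C^d$ of the $s_i$. It is a sum of projectors $e_\mu$, so $r(e_\xi)$ is the differential of a cocharacter $\gamma_\xi$. Put $c_\xi=1+\sum u_\alpha\xi^\alpha$. Modulo $\mathfrak m$, $\Delta$ is a product of positive powers of the $c_\xi$. Thus the $c_\xi$ are units in $A'=A[u,\Delta^{-1}]$, and
$$g(u)=\Big(\sum_\xi c_\xi e_\xi\Big)(1+w),$$
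where $w$ lies in the ideal $I\subset A'[\phi]$ generated by the $n_i$.

Modulo $\mathfrak m$, the elements of $I$ and of $r(I)$ have only positive weights for a regular dominant cocharacter. They are therefore nilpotent. Define
$$\nu_A=\prod_\xi\gamma_\xi(c_\xi)\cdot\exp\big(r(\log(1+w))\big)\in G(A').$$
Both series are finite.

At an $A$-valued point $u$, choose logarithms $\ell_\xi\in A$ of the $c_\xi$. By (4.1), equation (4.2) holds for $z=\sum\ell_\xi e_\xi+\log(1+w)$. The local factors of $A[\phi]$ are the $e_\xi A[\phi]$. So any other logarithm in $A[\phi]$ differs from $z$ by an element of $\sum_\xi2\pi i\,\mathbb Ze_\xi$. Since $\exp(2\pi i\,r(e_\xi))=1$, the claim follows.

**Step 2: the universal tuple.** Let $\Lambda$ be the coordinate ring over $\mathbb Q$ of the scheme of commuting tuples. Consider
$$\hat\nu=\exp\big(r(\log g(u))\big)\in\mathrm{Mat}_n(\Lambda[[u]]).$$
Under any map from $\Lambda$ to a test algebra $A$, this becomes the Taylor series of $\nu_A$, by (4.2).

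Embed $\Lambda$ in a finite product of test algebras. For large $m$, the series $\Delta^m\hat\nu$ is a polynomial over each factor, hence a polynomial over $\Lambda$. Thus $\hat\nu$ defines a matrix $\nu(\phi,u)$ over $\Lambda[u,\Delta^{-1}]$. It satisfies (4.2) over every test algebra.

**Step 3: spreading out.** Over test algebras, (4.1) and (4.2) show that $\nu(\phi,u)$ lies in $G$ and satisfies (a), (b) and (c). It depends only on the matrix $g(u)$, because a logarithm can be chosen in $\mathbb C[g(u)]$. For (d), describe $P$ by a cocharacter. If $\phi$ has only nonnegative weights, so do $z$ and $r(z)$, and hence $\exp r(z)\in P(A)$.

Each of these finitely many assertions says that certain regular functions vanish on an affine scheme of finite type. For example, multiplicativity is an identity on the scheme of $(\phi,u,u',u'')$ with $g(u)g(u')=g(u'')$ invertible. The identities hold over all test algebras, so they hold over $\mathbb Q$. They therefore hold over $\mathbb Z[1/N]$ for a suitable $N$. ∎

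**Lemma 4.2.** *If $A$ has characteristic $p\nmid N$, then $r(x^p)=r(x)^p$ for $x\in A[\phi]$.*

*Proof.* Let $\chi$ be the characteristic polynomial of $x$, and let $\Gamma$ be the unit group scheme of the finite free algebra $A[z]/(\chi)$. The rule $f\mapsto\nu(f(x))$ is a homomorphism $\Gamma\to G_A$. By (c), its differential is $f\mapsto r(f(x))$. The differential of a homomorphism preserves the $p$-operation, which is the $p$-th power on both sides. ∎

## 5. Twisting

In this section $p\nmid N$. For a $k$-scheme $S$, consider triples $(E,\nabla,\varphi)$. Here $(E,\nabla)$ is a flat $G$-bundle on $X_S/S$, and $\varphi$ is a horizontal section of $\operatorname{ad}E\otimes F^*\Omega_{X'}$ with commuting components.

We use the following local description. Trivialize $E$ over an étale affine $\operatorname{Spec}A$, and write $\varphi$ in a frame pulled back from $X'$. For a vector field $v$, write $\nabla_v=v+\omega$ with $\omega\in\mathfrak g(A)$. The operation on matrices
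$$\Theta(x)=x+\epsilon[\nabla_v,x]$$
is base change along $1+\epsilon v:A\to A[\epsilon]$, followed by conjugation by $1+\epsilon\omega\in G(A[\epsilon])$. It fixes $\varphi$. In particular, the characteristic polynomial of $\varphi$ is horizontal, so it is the pullback of a point of $B(S)$.

Let $\mathcal T_c$ be the $B$-stack of triples with $\Psi(\nabla)=c\varphi$. Cartier descent for $G$-bundles [CZ, Appendix A] gives $\mathcal T_0=\mathrm{Higgs}_G$. The $p$-curvature is horizontal and has commuting components [Ka, 5.2], so $\mathcal T_1=\mathrm{Loc}_G$.

**Proposition 5.1.** *There are morphisms*
$$\mathcal H_c\times_B\mathcal T_{c'}\to\mathcal T_{c'+Mc},\qquad(L,\mathcal E)\mapsto L*\mathcal E,$$
*which are unital and associative for the tensor product of flat line bundles. The pairs $(E,\varphi)$ underlying $L*\mathcal E$ and $\mathcal E$ are Zariski locally isomorphic.*

*Proof.* Work over a $B$-scheme $S$. Let $\mathcal A$ be the direct image of $\mathcal O_{Z_S^\dagger}$ on $X_S$. Apply Cayley–Hamilton to a linear combination of the components of $\varphi$ with indeterminate coefficients. This gives a horizontal algebra homomorphism $f\mapsto f(\varphi)$ from $\mathcal A$ to the endomorphisms of the associated rank $n$ bundle.

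By Lemma 4.1, we obtain homomorphisms
$$a:\mathcal A^\times\to\operatorname{Aut}(E,\varphi),\quad f\mapsto\nu(f(\varphi)),\qquad
\dot a:\mathcal A\to\operatorname{ad}E,\quad f\mapsto r(f(\varphi)).$$
The map $\dot a$ is horizontal, because $r$ is equivariant. Its values commute with one another and with $\varphi$, by (4.1). They commute with the values of $a$, by (b) and equivariance.

By naturality and (a), $\nu$ commutes with $\Theta$. Using (b) and (c), we get
$$\Theta(a(f))=\nu\big(f(\varphi)+\epsilon(vf)(\varphi)\big)=a(f)\big(1+\epsilon\,\dot a(f^{-1}vf)\big).$$
Equivalently,
$$a(f)^{-1}\circ\nabla\circ a(f)=\nabla+\dot a(f^{-1}df).\tag{5.1}$$

Since $Z_S^\dagger\to X_S$ is finite, $L$ is free over $\mathcal A$ Zariski locally on $X_S$. For a local generator $e$ with connection form $\theta_e$, put
$$\nabla_e=\nabla+\dot a(\theta_e).$$
Its curvature is $\dot a(d\theta_e)=0$, and $\varphi$ remains horizontal.

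Let $v$ be a coordinate vector field and put $f=\theta_e(v)$. Jacobson's formula and Lemma 4.2 give
$$(\nabla_v+\dot a(f))^p=\nabla_v^p+\dot a(f^p+v^{p-1}f).$$
Hence
$$\Psi(\nabla_e)=c'\varphi+\dot a(c\lambda)=(c'+Mc)\varphi.$$

If $e'=fe$ is another generator, (5.1) shows that $a(f)$ is an isomorphism $(E,\nabla_{e'},\varphi)\to(E,\nabla_e,\varphi)$. These isomorphisms satisfy the cocycle condition, since $a$ is a homomorphism. Gluing defines $L*\mathcal E$.

The maps $a$ and $\dot a$ depend only on $(E,\varphi)$. Under tensor product, transition functions multiply and connection forms add. This gives the unit and associativity isomorphisms. Everything commutes with base change in $S$. ∎

Fix a polarization of $X$. A flat or Higgs $G$-bundle is *slope semistable* if $\deg\operatorname{ad}E_P\le0$ for every reduction $E_P$ of the following kind:

* $P$ is a maximal proper standard parabolic;
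* $E_P$ is defined on an open set whose complement has codimension at least two;
* $E_P$ is compatible with the connection or Higgs field.

It is *slope stable* if these inequalities are strict.

**Lemma 5.2.** *Let $L$ be a geometric point of $\mathcal H_{1/M}$ whose line bundle is algebraically equivalent to zero. Then $L*-$ preserves and reflects slope semistability and stability. The bundle underlying $L*F^*(E',\phi)$ is deformation equivalent to $F^*E'$.*

*Proof.* By (c) and (d) of Lemma 4.1, twisting also applies to $P$-bundles on open subsets of $X$. It commutes with extension of structure group to $G$, and twisting by $L^{-1}$ is its inverse. Together with Cartier descent, this gives a bijection
$$E'_P\longleftrightarrow L*F^*E'_P$$
between the reductions on the two sides.

The underlying twisted bundle does not involve the connection on $L$, and it is defined for families of line bundles. This proves the last assertion.

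Let $L$ vary over a smooth connected curve $\Gamma$, and let $X^\circ$ be the domain of the reduction. Then $\det\operatorname{ad}(L*F^*E'_P)$ is a line bundle on $X^\circ\times\Gamma$. It extends to the smooth variety $X\times\Gamma$, so its degree on fibres is constant. Consequently
$$\deg\operatorname{ad}(L*F^*E'_P)=\deg\operatorname{ad}F^*E'_P=p\deg\operatorname{ad}E'_P.\qquad∎$$

## 6. Proof of Theorem A

**Lemma 6.1.** *Let $\mathcal C$ be a complex of $p$-torsion-free abelian groups, and $\hat{\mathcal C}$ its termwise $p$-adic completion. If $H^2(\mathcal C)$ has no $p$-torsion, neither does $H^2(\hat{\mathcal C})$.*

*Proof.* The hypothesis says that $H^1(\mathcal C)\to H^1(\mathcal C/p)$ is surjective. This map factors through $H^1(\hat{\mathcal C})$. Now use that $\hat{\mathcal C}$ is $p$-torsion-free and $\hat{\mathcal C}/p=\mathcal C/p$. ∎

*Proof of Theorem A.* Take $M,N$ from Lemma 4.1, and require $p_0\ge N$. By Noetherian induction, it suffices to prove the theorem over some nonempty open subset of an integral $S_0$. If its generic point has positive characteristic, take $p_0$ larger than that characteristic. Otherwise, shrink to $S_0=\operatorname{Spec}R$ with $R$ smooth over $\mathbb Z$.

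After further shrinking, the modules $H^0(\mathcal X,\mathrm{Sym}^i\Omega_{\mathcal X/R})$ for $i\le n$ are free and commute with base change. Form the Hitchin base $\mathcal B$ and the spectral scheme $\mathcal Z\subset T^*(\mathcal X/R)\times_R\mathcal B$ over $R$.

The map $\mathcal Z\to\mathcal B$ is proper. So each $H^j(\mathcal Z,\mathcal O)$ is a finite module over the finitely generated $R$-algebra $\mathcal O(\mathcal B)$. By generic freeness, after shrinking again, $\mathcal Z$ and all these modules are flat over $R$. Their formation then commutes with every base change on $R$.

Let $X$ be a geometric fibre of characteristic $p>p_0$. Its Frobenius twist $X'$ is also the fibre at a homomorphism $R\to k$. By smoothness, this homomorphism lifts to $R\to W(k)$. The module
$$H^2(\mathcal Z_{W(k)},\mathcal O)=H^2(\mathcal Z,\mathcal O)\otimes_RW(k)$$
is flat over $W(k)$. Lemma 6.1, applied to a Čech complex, shows that the $p$-adic completion $\mathfrak Z$ of $\mathcal Z_{W(k)}$ satisfies the hypothesis of Theorem B. Its special fibre is the spectral scheme $Z$.

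Theorem B gives an étale surjection $U\to B$ and an object $L\in\mathcal H_{1/M}(U)$ that is fibrewise algebraically equivalent to zero. This proves (1).

Proposition 5.1 gives an action of $\mathcal P=\mathcal H_0$ on $\mathrm{Higgs}_G=\mathcal T_0$. It also gives a morphism $\mathcal H\times^{\mathcal P}\mathcal T_0\to\mathcal T_1=\mathrm{Loc}_G$. Over $U$, this morphism is $L*-$, which has inverse $L^{-1}*-$. This proves (2). Part (3) follows from Proposition 5.1 and Lemma 5.2. ∎

**Corollary 6.2.** *Suppose $X'$ has a smooth formal lift $\mathfrak X/W(k)$ such that $H^2(\mathfrak X,\mathrm{Sym}^mT_{\mathfrak X})$ has no $p$-torsion for every $m\ge0$. Then conclusions (1)–(3) hold for $\mathrm{GL}_n$ with any $p$, for $\mathrm{SL}_n$ with $p\nmid n$, and for $\mathrm{SO}_n$ and $\mathrm{Sp}_n$ with $p\ne2$.*

*Proof.* By Lemma 6.1, Theorem B applies with $\mathfrak Z=T^*\mathfrak X$. Use the explicit maps $\nu$ from §4. ∎

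This covers curves, abelian varieties and, by the Künneth formula, their products.

**Remark 6.3.** Theorem B also recovers [CZ, Theorem 1.1] for curves whenever $p$ is prime to the order $w$ of the Weyl group. The regular centralizer $J$ is open in the Weyl invariants of the Weil restriction of $T_0$ from the cameral cover [Ng, §2.4]. That Weil restriction has connected fibres, so the Weyl group norm maps it to $J$. The norm multiplies the tautological section $\tau$ by $w$.

Apply Theorem B with $\mathfrak Z=T^*\mathfrak X$ and $c=1/w$ to each component of the tautological $\operatorname{Lie}T_0$-valued form on the cameral cover. Pushing out by the norm gives a flat $J$-torsor with $p$-curvature $\tau$, étale locally on the Hitchin base.

## 7. Proof of Theorem C

The first lemma refines Zhang's observation [Zh] that non-closed one-forms obstruct splitting.

**Lemma 7.1.** *Let $Y/k$ be smooth, projective and connected, with a non-closed global one-form $\eta$. Only finitely many $t\in k$ have the property that $t\eta$ is the $p$-curvature of a rank one integrable connection over $k(Y)$.*

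*Proof.* Such a connection extends to a line bundle on $Y$. Indeed, take the $\mathcal O_Y$-module generated by a nonzero vector and all its iterated derivatives. It is coherent, because in local coordinates each $\nabla_{\partial_i}^p$ is multiplication by a regular function. Its double dual is the required line bundle $L_t$.

The group $\operatorname{Pic}(Y)/p$ is finite, since $\operatorname{Pic}^0(Y)(k)$ is divisible and the Néron–Severi group is finitely generated. The $p$-th power of a line bundle has a connection with zero $p$-curvature. So if $L_t$ and $L_{t'}$ agree in $\operatorname{Pic}(Y)/p$, then (2.1) gives
$$(t-t')\eta=\omega-\mathsf C\omega$$
for a closed global form $\omega$.

Choose a linear projection $\varpi$ from global forms onto closed global forms, with $\varpi\eta=0$. Then $\omega=\varpi\mathsf C\omega$. A $p^{-1}$-linear operator on a finite-dimensional space has finitely many fixed vectors. Thus $t-t'$ takes finitely many values. ∎

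Now consider the ball quotient. Its canonical class $K$ is ample, and $K^2=3c_2$. Its Kähler–Einstein metric makes $\Omega$ semistable with respect to $K$. By the restriction theorem [MR], $\Omega|_D$ is semistable for some smooth curve $D\in|mK|$.

The $\mathbb Q$-twist $\Omega|_D\langle-\frac49K\rangle$ is semistable of positive degree, hence ample in characteristic zero [La, §6.4]. Ampleness is open in families. After enlarging and shrinking $R$, these ampleness properties hold on all geometric fibres, and $R$ is smooth over $\mathbb Z$. Enlarging $R$ is harmless, by Chevalley's theorem. Every geometric fibre $X$ of positive characteristic now lifts to $W(k)$.

Fix such an $X$, and put $q=p^e$. Finite pullback preserves ampleness. Therefore
$$\begin{aligned}
&\text{quotient line bundles of }F^{e*}\Omega|_D\text{ have degree }>\tfrac49\,q\,K\!\cdot\!D,\\
&\text{line subsheaves of }F^{e*}\Omega|_D\text{ have degree }<\tfrac59\,q\,K\!\cdot\!D.
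\end{aligned}\tag{7.1}$$

**Lemma 7.2.** *For any line bundle $A$ and all large $e$, the bundle $E_q=F^{e*}\Omega\otimes A^{-1}$ is generically generated by global sections.*

*Proof.* By Serre duality, $H^2(E_q)^*=\operatorname{Hom}(F^{e*}\Omega,A\otimes K)$. Divide a nonzero homomorphism by the largest possible power of the equation of $D$, and restrict to $D$. This gives a quotient line bundle of degree at most $(A+K)\cdot D$, contradicting (7.1) for large $q$. So $H^2(E_q)=0$, and Riemann–Roch gives
$$h^0(E_q)\ge\frac{K^2-2c_2}2\,q^2-O(q)=\frac{27}{162}K^2q^2-O(q).$$

Suppose all sections lie in a saturated rank one subsheaf $\mathcal N$. Then $\mathcal N$ is invertible, and $\mathcal N|_D\to E_q|_D$ is injective. By (7.1), $\mathcal N\cdot D\le\frac59q\,K\cdot D+O(1)$. Filtering sections by order of vanishing along $D$ gives
$$h^0(\mathcal N)\le\sum_{j\ge0}\max(0,\ \mathcal N\!\cdot\!D-jD^2+1)\le\frac{25}{162}K^2q^2+O(q).$$
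The two estimates contradict each other for large $q$. ∎

**A spectral surface with a non-closed form.** Choose $A$ very ample with $A\otimes T_X$ globally generated. Choose $e\ge1$ and a closed point $x$ at which $E_q$ is globally generated.

Then some homomorphism $\alpha:\Omega\to F^{e*}\Omega$ is invertible at $x$. Also, global sections of $F^{e*}\Omega=E_q\otimes A$ realize all $1$-jets at $x$. In local coordinates centred at $x$, choose such a section $s$ with
$$\alpha^{-1}s\equiv x_1\,dx_2\pmod{\mathfrak m_x^2}.$$

Consider the closed subscheme of $T^*X$ defined by
$$F^{e*}\lambda-\alpha(\lambda)+s=0.$$
Its local equations are $\xi_i^q-\sum_j\alpha_{ij}\xi_j+s_i=0$. So it is finite over $X$ and étale at $(x,0)$. At that point $\lambda\equiv x_1dx_2$ modulo $\mathfrak m_x^2$, so $d\lambda\ne0$.

Let $Y_1$ be the normalization of the component through $(x,0)$. The map $f:Y_1\to X$ is finite and separable, say of degree $n$. It is flat, since a normal surface is Cohen–Macaulay. On a projective resolution of $Y_1$, the form $\lambda$ is regular and not closed. By Lemma 7.1, we can choose $t\in k^\times$ such that $t\lambda$ is not the $p$-curvature of a rank one integrable connection over $k(Y_1)$.

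**The empty fibre.** Let $b$ be the characteristic polynomial of the rank $n$ Higgs bundle $(f_*\mathcal O_{Y_1},t\lambda)$. Over the geometric generic point of $X$, the spectral scheme $Z_b$ is defined by $\prod_j(\lambda-\eta_j)=0$ for $n$ distinct covectors $\eta_j$.

This scheme consists of those $n$ reduced points. Indeed, near $\eta_j$, multiplication by the other factors is a fibrewise injective map $\mathrm{Sym}^1\to\mathrm{Sym}^n$. So the generic fibre of $Z_b$ is $\operatorname{Spec}k(Y_1)$, embedded by $t\lambda$. By separability, the generic fibre of $Z_b^\dagger$ has coordinate ring
$$k(X)\otimes_{F,k(X)}k(Y_1)\simeq k(Y_1),\qquad a\otimes h\mapsto ah^p.$$
Its canonical derivation is the exterior derivative.

Suppose a flat bundle of rank $n$ lay over $b$. By Cayley–Hamilton, its generic fibre would be a vector space over this field. That space would have dimension one, and would carry an integrable connection with $p$-curvature $t\lambda$. This contradicts the choice of $t$ and proves Theorem C. ∎

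## References

* [BB] R. Bezrukavnikov, A. Braverman, *Geometric Langlands correspondence for D-modules in prime characteristic: the GL(n) case*, Pure Appl. Math. Q. 3 (2007).
* [BL] B. Bhatt, J. Lurie, *The prismatization of p-adic formal schemes*, arXiv:2201.06124.
* [BMR] R. Bezrukavnikov, I. Mirković, D. Rumynin, *Localization of modules for a semisimple Lie algebra in prime characteristic*, Ann. of Math. 167 (2008).
* [CZ] T.-H. Chen, X. Zhu, *Non-abelian Hodge theory for algebraic curves in characteristic p*, Geom. Funct. Anal. 25 (2015); arXiv:1306.0299.
* [dCGZ] M. de Cataldo, M. Groechenig, S. Zhang, *The de Rham stack and the variety of very good splittings of a curve*.
* [dCZ] M. de Cataldo, S. Zhang, *Logarithmic non-abelian Hodge theory for curves in prime characteristic*, arXiv:2501.09850.
* [DI] P. Deligne, L. Illusie, *Relèvements modulo p² et décomposition du complexe de de Rham*, Invent. Math. 89 (1987).
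* [EGA] A. Grothendieck, J. Dieudonné, *Éléments de géométrie algébrique* III, IV.
* [Gr] M. Groechenig, *Moduli of flat connections in positive characteristic*, Math. Res. Lett. 23 (2016).
* [Ha] Y. Hao, *A Simpson correspondence for abelian varieties in characteristic p > 0*, arXiv:1910.12405.
* [He] B. Heuer, *A p-adic Simpson correspondence for smooth proper rigid varieties*, Invent. Math. (2025).
* [HZ] A. Fernandez Herrero, S. Zhang, *Semistable non abelian Hodge theorem in positive characteristic*, arXiv:2310.09923.
* [Il] L. Illusie, *Complexe de de Rham–Witt et cohomologie cristalline*, Ann. Sci. ÉNS 12 (1979).
* [Ka] N. Katz, *Nilpotent connections and the monodromy theorem*, Publ. Math. IHÉS 39 (1970).
* [KT] D. Kubrak, R. Travkin, *Resolutions with conical slices and descent for the Brauer group classes of certain central reductions of differential operators in characteristic p*, arXiv:1611.08340.
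* [La] R. Lazarsfeld, *Positivity in Algebraic Geometry II*, Springer, 2004.
* [LSZ] G. Lan, M. Sheng, K. Zuo, *Nonabelian Hodge theory in positive characteristic via exponential twisting*, Math. Res. Lett. 22 (2015).
* [MR] V. Mehta, A. Ramanathan, *Semistable sheaves on projective varieties and their restriction to curves*, Math. Ann. 258 (1982).
* [Ng] B. C. Ngô, *Le lemme fondamental pour les algèbres de Lie*, Publ. Math. IHÉS 111 (2010).
* [OV] A. Ogus, V. Vologodsky, *Nonabelian Hodge theory in characteristic p*, Publ. Math. IHÉS 106 (2007).
* [Po] D. Popescu, *General Néron desingularization and approximation*, Nagoya Math. J. 104 (1986).
* [Sh] S. Shen, *Non-abelian Hodge correspondence for semistable parabolic connections on curves in positive characteristic*, arXiv:2611.18317.
* [SSW] M. Sheng, H. Sun, J. Wang, *A nonabelian Hodge correspondence for principal bundles in positive characteristic*, arXiv:2405.09947.
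* [Zh] S. Zhang, *A note on Azumaya algebras and one-forms*, arXiv:2605.30279.
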